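\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wto}{\rightharpoonup}

\title[Generic soliton resolution for 3D NLS]
{Soliton resolution for generic perturbations of the non-radial 3D cubic
nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

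\begin{document}

\begin{abstract}
Below the ground state threshold, $H^1$ solutions of the 3D focusing cubic
nonlinear Schr\"odinger equation scatter without any symmetry assumption, by
Duyckaerts-Holmer-Roudenko \cite{DHR}. Larger bounded solutions are conjectured
to split into solitary waves and radiation. We prove such a splitting, for
non-radial solutions of any size, once a generic and arbitrarily small smooth
term $\eps g(x,|u|^2)u$ is added to the equation. If $g$ is periodic in $x$, every
bounded solution is asymptotically a finite sum of standing waves, a free wave and
a dispersive error. If $g$ decays in $x$, we get one standing wave, a free wave
and an error tending to zero in $\dot H^1$. This second statement covers the
bounded radial solutions of the focusing equation and all solutions of the
defocusing equation with a Schwartz potential. The main step is a rigidity theorem
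with no threshold: for generic $g$, a bounded solution that does not radiate is a
standing wave.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is the focusing cubic nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{E:cubic}
i\partial_tu+\Delta u+|u|^2u=0,\qquad u(0)=u_0\in H^1(\R^3),
\end{equation}
whose flow preserves the mass and the energy
$$
M[u]=\int|u|^2,\qquad E[u]=\frac12\int|\nabla u|^2-\frac14\int|u|^4 .
$$
Let $e^{it}Q_0$ be the ground state solution. If $M[u]E[u]<M[Q_0]E[Q_0]$ and
$\|u_0\|_{L^2}\|\nabla u_0\|_{L^2}<\|Q_0\|_{L^2}\|\nabla Q_0\|_{L^2}$, then $u$
scatters. This is due to Holmer-Roudenko \cite{HR} for radial data and to
Duyckaerts-Holmer-Roudenko \cite{DHR} in general. When the second inequality is
reversed, finite time blow-up without symmetry was recently obtained by Yang
\cite{Y}. Duyckaerts-Roudenko \cite{DR} studied the threshold itself, and
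Nakanishi-Schlag \cite{NS} studied radial solutions slightly above it.

Far above the threshold, the soliton resolution conjecture predicts that a solution
which stays bounded in $H^1$ splits into finitely many solitary waves and a free
wave; see Soffer \cite{So}. Komech's version of the conjecture (see \cite{KK2})
asserts attraction to solitary waves for \emph{generic} Hamiltonian equations with
a given symmetry group. Tao showed that the part of a bounded solution which does
not disperse is asymptotically compact, in a weak sense for radial solutions of
\eqref{E:cubic} \cite{T1} and in a strong sense in high dimensions \cite{T2,T3};
see also Liu-Soffer \cite{LS}. These works leave open whether the limiting objects
are solitary waves, or could be breathers or something more complicated. That
identification is known when there is a special structure, such as complete
integrability \cite{BJM}, channels of energy for wave equations \cite{DKM}, or a
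nonlinearity concentrated at a point \cite{KK1}. It is also known for \emph{small}
solutions of NLS with a potential, under generic conditions of Fermi golden rule
type \cite{SW,CM}.

In this paper we make the identification for large solutions of generic equations
\begin{equation}\label{E:NLS}
i\partial_tu+\Delta u+f(x,|u|^2)\,u=0,\qquad (t,x)\in\R\times\R^3 .
\end{equation}
Write $C_b^\infty$ for the space of real functions on $\R^3\times[0,\infty)$ that
are bounded together with all their derivatives. A real function $f(x,s)$ is
\emph{admissible} if $V=f(\cdot,0)$ is a Schwartz function and
$\partial_sf\in C_b^\infty$. Examples are $s$, $s/(1+s)$ and $V(x)-s$. A solution
is called \emph{bounded} if it is defined on $[0,\infty)$ and bounded there in
$H^1$. The standing waves of \eqref{E:NLS} are the solutions $e^{i\omega t}Q$ with
$Q$ in
$$
\cQ=\{\,Q\in H^1:\ \Delta Q+f(x,|Q|^2)Q=\omega Q\ \text{ for some }\omega\ge0\,\}.
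$$
This set contains $0$ and is invariant under multiplication by $e^{i\theta}$.

We fix an admissible $f_0$ and take
\begin{equation}\label{E:f}
f=f_0+\eps g,\qquad \eps\in\R\setminus\{0\}.
\end{equation}
Here $g\in C_b^\infty$, $g(x,0)=0$, and $g$ lies in one of three Fr\'echet spaces:
\begin{itemize}
\item $\cG_\per$: $g$ is $\Z^3$-periodic in $x$;
\item $\cG_\loc$: $\la x\ra^jg\in C_b^\infty$ for every $j$;
\item $\cG_\rad$: $g\in\cG_\loc$ and $g$ is radial in $x$.
\end{itemize}
A statement holds for \emph{generic} $g$ if it holds on a dense $G_\delta$ subset of
the space in question. The first result applies in particular to $f_0(x,s)=s$, that
is, to arbitrarily small perturbations of \eqref{E:cubic}.

\begin{theorem}\label{T:per}
Let $f_0$ be admissible and $\Z^3$-periodic in $x$. For generic $g\in\cG_\per$, the
following holds for every $\eps\ne0$ and every bounded solution $u$ of
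\eqref{E:NLS}--\eqref{E:f}. There is $u_+\in H^1$ such that every sequence
$t_n\to+\infty$ has a subsequence along which
\begin{equation}\label{E:resolution}
u(t_n)=\sum_{j=1}^JQ_j(\cdot-y_n^j)+e^{it_n\Delta}u_++r_n .
\end{equation}
Here $0\le J<\infty$, $Q_j\in\cQ\setminus\{0\}$, $y_n^j\in\Z^3$,
$|y_n^j-y_n^l|\to\infty$ for $j\ne l$, and
\begin{equation}\label{E:remainder}
\|e^{it\Delta}r_n\|_{L^\infty(\R,L^3)}+\|e^{it\Delta}r_n\|_{L^5(\R\times\R^3)}
+\sup_{y\in\R^3}\|r_n\|_{H^1(B(y,1))}\longrightarrow0 .
\end{equation}
\end{theorem}

When no solitary wave can escape to spatial infinity, the error is small in a
stronger norm.

\begin{theorem}\label{T:loc}
Let $f_0$ be admissible. For generic $g\in\cG_\loc$, statements \textup{(1)} and
\textup{(2)} hold for every $\eps\ne0$ and every bounded solution $u$ of
\eqref{E:NLS}--\eqref{E:f}.
\begin{enumerate}
\item Every sequence $t_n\to+\infty$ has a subsequence along which $u(t_n)$ converges
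in $H^1_\loc$ to an element of $\cQ$.
\item Suppose that $f_0(x,s)\to a_\infty s$ as $|x|\to\infty$, locally uniformly in
$s$, with $a_\infty\le0$. Then there are $u_+\in H^1$ and a family $Q(t)\in\cQ$,
bounded in $H^1$, such that
\begin{equation}\label{E:strong}
\lim_{t\to+\infty}\big\|u(t)-Q(t)-e^{it\Delta}u_+\big\|_{\dot H^1}=0 .
\end{equation}
\end{enumerate}
If $f_0$ is radial in $x$, then for generic $g\in\cG_\rad$ and every $\eps\ne0$, all
bounded radial solutions satisfy \eqref{E:strong}. No condition at infinity is
needed in this case, so $f_0(x,s)=s$ is allowed.
\end{theorem}

Only the equation is generic in these statements. There is no exceptional set of
data, no smallness, and no spectral hypothesis on the standing waves. Boundedness has
to be assumed in the focusing case because of blow-up. It is automatic when $f_0$ is
bounded above, and the theorems then describe every $H^1$ solution
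(\S\ref{S:defocusing}).

\begin{remark}
We do not treat $\eps=0$, and the conjecture for \eqref{E:cubic} itself remains open.
We also do not show that the errors tend to zero in $L^2$, that $r_n$ in
Theorem \ref{T:per} tends to zero in $\dot H^1(\R^3)$, or that the limiting profiles
are independent of the sequence $t_n$.
\end{remark}

Like \cite{DHR}, the proof has a compactness part and a rigidity part, in the manner
of Kenig-Merle \cite{KM}. The compactness part produces \emph{nonradiative}
solutions, which emit no free wave in either time direction. It uses the
decomposition of Tao \cite{T1,T2}. Below the threshold, the rigidity part rests on
the virial identity, which is not available at large energies.

Our replacement is the following mechanism. A nonradiative solution $U$ of a smooth
equation has very little content at high frequencies (\S\ref{S:high}). Suppose that
$|U(t,x_0)|$ is not constant in $t$. Add to $f$ a term of size $N^{-M}$, supported
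very near $x_0$ and oscillating with frequency $N$ in the variable $s=|u|^2$. It acts
as a point source with time frequency of order $N$, and emits a wave whose size is a
fixed power of $N$. The rest of the nonlinearity is too weak at that frequency to
cancel the wave, so the solution radiates. The estimates are uniform over all
solutions of a given size, and Baire's theorem applies (\S\ref{S:rigidity}). We never
linearize around $U$, and $U$ need not be almost periodic.

The idea that a generic nonlinearity destroys localized oscillations by coupling
their harmonics to radiation goes back to Sigal \cite{Si} and underlies
\cite{SW,CM}. The point source was suggested by the model of Komech-Komech
\cite{KK1}, who argue differently, through the Titchmarsh convolution theorem.
Genericity with respect to an $x$-dependent nonlinearity is the usual notion for
parabolic equations; see Brunovsk\'y-Pol\'a\v cik \cite{BP}. The convergence in
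$\dot H^1$ (\S\ref{S:gradient}) uses the double Duhamel argument, as in \cite{T2}.
That argument diverges in three dimensions, and we supply the missing decay by an
exterior Strichartz estimate.

\section{Radiation and nonradiative solutions}\label{S:prelim}

For admissible $f$, put
$$
\|f\|_j=\sum_{|\alpha|\le j}\|\la x\ra^j\partial^\alpha V\|_{L^\infty}
+\|\partial_sf\|_{C^j},\qquad F(u)=f(x,|u|^2)u .
$$
The letter $A$ denotes a bound for the $L^\infty_tH^1_x$ norm of the solutions under
study. In this section constants depend only on $A$ and $\|f\|_4$. We have
\begin{equation}\label{E:pointwise}
\begin{aligned}
|F(u)-F(u')|&\lesssim(\la x\ra^{-4}+|u|^2+|u'|^2)\,|u-u'|,\\
|\nabla F(u)|&\lesssim(\la x\ra^{-4}+|u|^2)(|u|+|\nabla u|).
\end{aligned}
\end{equation}
By the $H^1$ theory \cite[Chapter 4]{Caz}, equation \eqref{E:NLS} is locally
well-posed, with uniqueness in $L^\infty_tH^1_x$, and Strichartz norms on time
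intervals $I$ of length one are controlled by $A$. Together with
\eqref{E:pointwise} and the Sobolev inequality, this gives
\begin{equation}\label{E:basic}
\|F(u(t))\|_{L^1}+\|\nabla F(u(t))\|_{L^1\cap L^{6/5}}
+\|u\|_{L^2(I,L^\infty)}+\|F(u)\|_{L^1(I,H^1)}\lesssim1 .
\end{equation}
We freely use the dispersive and Strichartz estimates \cite{KT}. We also use
Lions' lemma \cite[Lemma I.1]{L}: if $w_n$ is bounded in $H^1$ and
$w_n(\cdot+y_n)\wto0$ for every sequence $y_n$, then $w_n\to0$ in $L^p$ for $2<p<6$.

Let $P_{\le K}$ be the multiplier $\psi(\xi/K)$, where $\psi$ is smooth and radial,
equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Set $P_{>K}=1-P_{\le K}$ and
$P_L=P_{\le L}-P_{\le L/2}$. Sums over $L>K$ run over $L=2K,4K,\dots$ For $|I|=1$
define
\begin{gather*}
\|w\|_{W(I)}=\|w\|_{L^\infty(I,H^1)}+\|(i\partial_t+\Delta)w\|_{L^1(I,H^1)},\\
\|v\|_{X(I)}=\sup_{\|w\|_{W(I)}\le1}\|wv\|_{L^2(I\times\R^3)},\qquad
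\|v\|_X=\sup_{|I|=1}\|v\|_{X(I)} .
\end{gather*}
By \eqref{E:basic}, the functions $u$, $P_{\le L}u$ and $\la x\ra^{-2}$ are bounded in
$W(I)$. H\"older's inequality gives $\|v\|_{X(I)}\lesssim\|v\|_{L^2(I,L^p)}$ for
$3\le p\le\infty$. Throughout the paper,
$$
\nu=\tfrac9{20}.
$$

\begin{lemma}[Smoothing]\label{L:smoothing}
If $K\ge1$ and $\hat\varphi$ vanishes for $|\xi|<K$, then
$\|e^{it\Delta}\varphi\|_X\lesssim K^{-\nu}\|\varphi\|_{L^2}$.
\end{lemma}

\begin{proof}
By summation we may assume that $\hat\varphi$ is supported where $|\xi|\sim K$. The
bilinear Strichartz estimate \cite{B,KV} states that if $\hat\varphi_1$ is supported
where $|\xi|\lesssim L\lesssim K$, then
$$
\|e^{it\Delta}\varphi_1\,e^{it\Delta}\varphi\|_{L^2(\R\times\R^3)}
\lesssim LK^{-1/2}\|\varphi_1\|_{L^2}\|\varphi\|_{L^2}.
$$
Let $\|w\|_{W(I)}\le1$. Apply this estimate to $P_{\le1}w$ and to the dyadic pieces of
$w$, using Duhamel's formula and Minkowski's inequality. We get
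$\|P_{\le K}w\;e^{it\Delta}\varphi\|_{L^2(I\times\R^3)}\lesssim
K^{-1/2}\log(2K)\|\varphi\|_{L^2}$. For the remaining part, use
$\|P_{>K}w\|_{L^\infty L^3}\lesssim K^{-1/2}$ and the $L^2L^6$ Strichartz estimate.
\end{proof}

For $T\ge1$, denote the near parts of the two Duhamel integrals by
$$
D_\pm^Tu(t)=-i\int_t^{t\pm T}e^{i(t-s)\Delta}F(u(s))\,ds .
$$
By \eqref{E:pointwise} and \eqref{E:basic}, on each unit interval $|\nabla F(u)|$ is
at most $|u|+\la x\ra^{-2}$ times a function bounded in $L^2_{t,x}$. Lemma
\ref{L:smoothing} and duality therefore yield
\begin{equation}\label{E:near}
\|P_{>K}\nabla D_\pm^Tu(t)\|_{L^2}\lesssim TK^{-\nu}.
\end{equation}

\begin{lemma}[Radiation term]\label{L:radiation}
Let $u$ be a bounded solution. Then $e^{-it\Delta}u(t)$ has a weak limit $u_+$ in
$H^1$ as $t\to+\infty$. The function $v(t)=u(t)-e^{it\Delta}u_+$ satisfies
\begin{gather}
v(t)=-i\int_t^\infty e^{i(t-s)\Delta}F(u(s))\,ds
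\quad\text{(weakly convergent in $H^1$)},\label{E:future}\\
\|e^{-is\Delta}v(t)\|_{L^\infty}+\|e^{is\Delta}(u(t)-e^{it\Delta}u_0)\|_{L^\infty}
\lesssim s^{-1/2}\qquad(s>0),\label{E:decay}\\
\lim_{K\to\infty}\ \sup_{t\ge0}\|P_{>K}\nabla v(t)\|_{L^2+L^\infty}=0 .
\label{E:freqtight}
\end{gather}
\end{lemma}

\begin{proof}
The function $e^{-it\Delta}u(t)$ is bounded in $H^1$, and its derivative
$ie^{-it\Delta}F(u(t))$ is $O(t^{-3/2})$ in $L^\infty$. This gives $u_+$ and
\eqref{E:future}. The dispersive estimate, applied to \eqref{E:future} and to the
Duhamel formula from time $0$, gives \eqref{E:decay}. It also gives
$\|\nabla(v-D_+^Tu)(t)\|_{L^\infty}\lesssim T^{-1/2}$, and \eqref{E:freqtight} follows
from \eqref{E:near}.
\end{proof}

We call $U$ \emph{nonradiative} if it solves \eqref{E:NLS} on $\R$, is bounded in
$H^1$, and
$$
e^{-it\Delta}U(t)\wto0\quad\text{as }t\to+\infty\text{ and as }t\to-\infty .
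$$
This class is invariant under time translations. As in Lemma \ref{L:radiation},
\begin{equation}\label{E:two}
U(t)=i\int_{-\infty}^te^{i(t-s)\Delta}F(U(s))\,ds
=-i\int_t^\infty e^{i(t-s)\Delta}F(U(s))\,ds,
\end{equation}
and hence
\begin{equation}\label{E:char}
\|e^{-it\Delta}U(t)\|_{L^\infty}\lesssim|t|^{-1/2}.
\end{equation}
Conversely, a solution bounded on $\R$ that satisfies \eqref{E:char} is nonradiative.

\begin{lemma}[Weak limits]\label{L:limits}
Let $u_n$ solve \eqref{E:NLS} with nonlinearity $f_n$ on intervals exhausting $\R$,
with $\|u_n\|_{L^\infty H^1}\le A$ and $\sup_n\|f_n\|_4<\infty$. Suppose that
$f_n(\cdot+y_n,\cdot)$ converges locally uniformly to an admissible $f_\infty$. Then,
along a subsequence, $u_n(t,\cdot+y_n)\wto U(t)$ for all $t$, where $U$ solves
\eqref{E:NLS} with nonlinearity $f_\infty$. The limit is nonradiative in each of the
following cases:
\begin{enumerate}
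\item every $u_n$ is nonradiative;
\item $u_n=u(t_n+\cdot)$, where $u$ is a bounded solution and $t_n\to+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivatives $\partial_tu_n$ are bounded in $H^{-1}$. By Ascoli's theorem a
subsequence of the translates converges in $C_\loc(\R,L^4_\loc)$, which suffices to
pass to the limit in the equation. In case (1), the bound \eqref{E:char} is uniform in
$n$ and passes to the limit. In case (2), apply \eqref{E:decay} at time $t_n+t$ with
$s=|t|$, using its first term if $t>0$ and its second if $t<0$. Since
$e^{it_n\Delta}u_+$ and $e^{it_n\Delta}u_0$ tend to $0$ in $L^4$, we again obtain
\eqref{E:char}.
\end{proof}

\section{Outline of the proof of the main results}\label{S:outline}

The following statement is proved in \S\S\ref{S:high}--\ref{S:rigidity}.

\begin{theorem}[Rigidity]\label{T:rigidity}
Let $f_0$ be admissible, and let $\cG$ be $\cG_\per$ or $\cG_\loc$. For generic
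$g\in\cG$ and every $\eps\ne0$, each nonradiative solution of
\eqref{E:NLS}--\eqref{E:f} has the form $e^{i\omega t}Q$ with $Q\in\cQ$. The same is
true for $\cG=\cG_\rad$ if $f_0$ and the solutions are radial.
\end{theorem}

We now deduce Theorem \ref{T:per} and part (1) of Theorem \ref{T:loc}. The rest of
Theorem \ref{T:loc} needs one more estimate and is completed in
\S\S\ref{S:gradient}--\ref{S:defocusing}.

\begin{proof}[Proof of Theorem \ref{T:loc}\,\textup{(1)}]
By Lemma \ref{L:limits} and Theorem \ref{T:rigidity}, a subsequence of $u(t_n)$
converges weakly to some $Q\in\cQ$. We have $e^{it_n\Delta}u_+\to0$ in $H^1_\loc$, and
\eqref{E:freqtight} shows that $v(t_n)\to Q$ in $H^1_\loc$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:per}]
We pass to subsequences without comment. Periodicity forces $V=0$, so
$|f(x,s)|\lesssim s$. For $Q\in\cQ\setminus\{0\}$ we then have
$$
\|\nabla Q\|_{L^2}^2\le\int f(x,|Q|^2)|Q|^2\lesssim\|Q\|_{L^4}^4
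\lesssim\|Q\|_{L^2}\|\nabla Q\|_{L^2}^3,
$$
and so $\|Q\|_{H^1}\gtrsim1$.

\medskip\noindent\emph{Step 1. Extraction of the profiles.}
Put $r_n^0=v(t_n)$. Suppose that we have found $Q_j$ and pairwise diverging $y_n^j$,
$j\le J$, with $v(t_n,\cdot+y_n^j)\wto Q_j$. Let
$r_n^J=v(t_n)-\sum_{j\le J}Q_j(\cdot-y_n^j)$. Assume that
$r_n^J(\cdot+y_n^{J+1})$ has a nonzero weak limit $Q_{J+1}$ for some
$y_n^{J+1}\in\Z^3$. Since $r_n^J(\cdot+y_n^j)\wto0$ for $j\le J$, the new sequence
diverges from the earlier ones. Thus $Q_{J+1}$ is also the weak limit of
$v(t_n,\cdot+y_n^{J+1})$, and of $u(t_n,\cdot+y_n^{J+1})$. Lattice translations
preserve $f$, so $Q_{J+1}\in\cQ$ by Lemma \ref{L:limits} and Theorem
\ref{T:rigidity}.

Because $\sum_j\|Q_j\|_{H^1}^2\le A^2$, the process stops at a finite $J$. With
$r_n=r_n^J$, we have \eqref{E:resolution}, and $r_n(\cdot+y_n)\wto0$ for every
sequence $y_n\in\R^3$.

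\medskip\noindent\emph{Step 2. Smallness of the remainder.}
We claim that $e^{is_n\Delta}r_n(\cdot+y_n)\wto0$ for all sequences $s_n$ and $y_n$.
For bounded $s_n$ this follows from Step 1. If $|s_n|\to\infty$, then
$e^{is_n\Delta}Q_j\to0$ in $L^4$, and it remains to consider $e^{is_n\Delta}v(t_n)$.
For $s_n\to-\infty$, this tends to $0$ in $L^\infty$ by \eqref{E:decay}. For
$s_n\to+\infty$, \eqref{E:decay} shows that it differs by $o(1)$ in $L^\infty$ from
$e^{i(s_n+t_n)\Delta}(u_0-u_+)$, which tends to $0$ in $L^4$. The claim follows.

Lions' lemma now gives $\|e^{it\Delta}r_n\|_{L^\infty L^3}\to0$. Interpolation with the
Strichartz bound in $L^4L^6$ gives convergence in $L^5_{t,x}$. Finally,
$P_{\le K}\nabla r_n\to0$ in $L^3$ for each $K$. With \eqref{E:freqtight}, this handles
the last term of \eqref{E:remainder}.
\end{proof}

\section{Control of the high frequencies}\label{S:high}

Write
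$$
GH(t)=i\int_{-\infty}^te^{i(t-s)\Delta}H(s)\,ds,\qquad
[H]_p=\sup_{|I|=1}\|H\|_{L^2(I,L^p)} .
$$

\begin{lemma}\label{L:linear}
For $K,T\ge1$,
\begin{equation}\label{E:linear}
\|P_{>K}GH\|_X\lesssim T^{-1/2}[H]_1+T\sum_{L>K}L^{-\nu}[P_LH]_{5/4}.
\end{equation}
In particular, $\|P_{>K}GH\|_X\lesssim K^{-1/10}([H]_1+[H]_{5/4})$.
\end{lemma}

\begin{proof}
Let $I=[t_0,t_0+1]$. The integral over $s<t_0-T$ is $O(T^{-1/2}[H]_1)$ in
$L^\infty(I\times\R^3)$. Put $I'=[t_0-T,t_0+1]$. The pair $(20/9,5)$ is Strichartz
admissible, so Lemma \ref{L:smoothing} gives
$$
\Big\|w\int_{I'}e^{i(t-s)\Delta}P_LH(s)\,ds\Big\|_{L^2(I\times\R^3)}
\lesssim L^{-\nu}\|w\|_{W(I)}\|P_LH\|_{L^{20/11}(I',L^{5/4})}.
$$
By the Christ-Kiselev lemma \cite{CK}, an integral operator bounded from $L^p_s$ to
$L^q_t$ with $p<q$ remains bounded when restricted to $s<t$. Since $20/11<2$, we
obtain \eqref{E:linear}. For the last assertion take $T=K^{1/5}$.
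\end{proof}

We next split the nonlinearity as $f+p$, and estimate the high frequencies of a
nonradiative solution in terms of the source created by $p$. It is essential that
high derivatives of $p$ do not enter the constants.

\begin{proposition}[High frequencies of a nonradiative solution]\label{P:high}
Let $f$ and $f+p$ be admissible. Let $U$ be a nonradiative solution for $f+p$ with
$\|U\|_{L^\infty H^1}\le A$. Put $F(u)=f(x,|u|^2)u$ and $S=p(x,|U|^2)U$. Then
$\|U\|_{L^\infty_{t,x}}\lesssim1$, and
\begin{equation}\label{E:low}
\|\nabla^jF(P_{\le L}U)\|_{L^\infty_t(L^1\cap L^\infty)}\lesssim_jL^j
\qquad(L\ge1,\ j\ge0).
\end{equation}
Suppose also that $\|P_{>K}GS\|_X\le\eta K^{-\gamma}$ for all $K\ge1$, where
$\eta\ge0$ and $0\le\gamma\le1$. Then, for every $m\ge1$,
\begin{equation}\label{E:high}
\|P_{>K}U\|_X\lesssim_mK^{-m}+\eta K^{-\gamma}\qquad(K\ge1).
\end{equation}
For given $j$ or $m$, the constants depend only on $A$, on $\|f+p\|_4$, and on finitely
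many seminorms of $f$.
\end{proposition}

\begin{proof}
\noindent\emph{Step 1. Low frequencies.}
By \eqref{E:two}, $U=G(F(U)+S)$. By \eqref{E:basic}, $P_K(F(U)+S)$ is $O(K^{-1})$ in
$L^1\cap L^{6/5}$. The norm of $e^{it\Delta}$ from $L^{6/5}$ to $L^\infty$, on
functions of frequency $K$, is $O(K^{1/2}\min(K^2,|t|^{-1}))$. Hence, for $K\ge1$,
$$
\|P_KU(t)\|_{L^\infty}\lesssim K^{-1/2}\int_0^1\min(K^2,s^{-1})\,ds
+K^{-1}\int_1^\infty s^{-3/2}\,ds\lesssim K^{-1/2}\log(2K).
$$
Thus $U$ is bounded, and $\nabla^jP_{\le L}U$ is $O(L^j)$ in $L^2\cap L^\infty$. We can
write $F(u)=Vu+f_1(x,|u|^2)|u|^2u$ with $f_1\in C_b^\infty$. The chain rule then gives
\eqref{E:low}.

\medskip\noindent\emph{Step 2. A recursion.}
By \eqref{E:pointwise},
\begin{equation}\label{E:difference}
|F(U)-F(P_{\le L}U)|\lesssim\big(\la x\ra^{-4}+|U|^2+|P_{\le L}U|^2\big)|P_{>L}U|.
\end{equation}
Each term on the right has the form $|w|\cdot|wP_{>L}U|$, with $w$ bounded in $W(I)$
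and hence in $L^\infty(L^2\cap L^{10/3})$. Setting $\alpha(L)=\|P_{>L}U\|_X$, we get
\begin{equation}\label{E:difference2}
[F(U)-F(P_{\le L}U)]_1+[F(U)-F(P_{\le L}U)]_{5/4}\lesssim\alpha(L).
\end{equation}
Take $L=K^{1-\theta}$ with $\theta=1/(20m)$. By \eqref{E:low} with $j\ge m/\theta$, the
function $P_{>K/2}F(P_{\le L}U)$ is $O(K^{-m})$ in $L^\infty_t(L^1\cap L^{5/4})$. Put
$\mu(K)=K^{-m}+\eta K^{-\gamma}$. Lemma \ref{L:linear} gives
$$
\alpha(K)\le CK^{-1/10}\alpha(K^{1-\theta})+C\mu(K).
$$
Since $\mu(K^{1-\theta})\le K^{1/20}\mu(K)$, the ratio $\alpha_1=\alpha/\mu$ satisfies
$$
\alpha_1(K)\le CK^{-1/20}\alpha_1(K^{1-\theta})+C .
$$
Also $\alpha\lesssim1$, so $\alpha_1(K)\lesssim K^m$. Use the latter bound for
$K\le(2C)^{20}$. For larger $K$ the coefficient in the recursion is at most $1/2$.
It follows that $\alpha_1$ is bounded.
\end{proof}

\begin{corollary}\label{C:smooth}
There is an absolute integer $j_0\ge4$ such that every nonradiative solution of
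\eqref{E:NLS} with $\|U\|_{L^\infty H^1}\le A$ satisfies
$\|U\|_{C^2(\R\times\R^3)}\le C(A,\|f\|_{j_0})$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{P:high} with $p=0$. Using \eqref{E:low}, \eqref{E:high} and
\eqref{E:difference2} with $L=K^{1/2}$, we find $[P_KF(U)]_1\lesssim K^{-10}$. The
kernel of $e^{it\Delta}P_K$ is $O(\min(K^3,|t|^{-3/2}))$, so \eqref{E:two} gives
$\|P_KU\|_{L^\infty_{t,x}}\lesssim K^{-7}$. This bounds six space derivatives of $U$.
The time derivatives are then controlled by the equation.
\end{proof}

\section{Rigidity theorem}\label{S:rigidity}

Let $\cG$ be one of the three spaces. When $\cG=\cG_\rad$, all solutions in this
section are radial, and we speak of the \emph{radial case}. The other two spaces form
the \emph{non-radial case}.

For an integer $A\ge1$ and $x_0\in\mathbb Q^3\setminus\{0\}$, let $\cB(A,x_0)$ be the set
of $g\in\cG$ for which there are $\eps$ and a nonradiative solution $U$ of
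\eqref{E:NLS}--\eqref{E:f} with
\begin{equation}\label{E:bad}
A^{-1}\le|\eps|\le A,\qquad\|U\|_{L^\infty H^1}\le A,\qquad
\big|\partial_t|U|^2(0,x_0)\big|\ge A^{-1}.
\end{equation}

\begin{proposition}\label{P:nowhere}
The set $\cB(A,x_0)$ is closed and has empty interior in $\cG$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:rigidity}]
By Baire's theorem, the complement of $\bigcup_{A,x_0}\cB(A,x_0)$ is a dense
$G_\delta$ set. Let $g$ belong to it, let $\eps\ne0$, and let $U$ be nonradiative.
No time translate of $U$ satisfies \eqref{E:bad} for any $A$ and $x_0$. Therefore
$\partial_t|U|^2$ vanishes on a dense set, and by Corollary \ref{C:smooth} it vanishes
everywhere. Lemma \ref{L:modulus} in the appendix concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:nowhere}]
Closedness follows from Lemma \ref{L:limits}. The last condition in \eqref{E:bad}
passes to the limit by Corollary \ref{C:smooth} and Ascoli's theorem.

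Suppose that $g$ is an interior point. Then there is an integer $j_1>j_0$ such that
$g+p\in\cB(A,x_0)$ whenever the seminorms of $p$ of order at most $j_1$ are small
enough. By Corollary \ref{C:smooth}, the solutions furnished by \eqref{E:bad} for these
nonlinearities obey a common bound $\|U\|_{C^2}\le B$.

\medskip\noindent\emph{Step 1. The perturbation.}
For such a solution put $\rho(t)=|U(t,x_0)|^2$. Note that $|\rho'|\le2B\rho^{1/2}$ and
$|\rho''|\le4B^2$. Hence there are $t_*,\rho_*\in(0,1)$, depending only on $A$ and $B$,
such that
$$
|\rho'(t)|\ge\frac1{2A},\qquad\rho_*\le\rho(t)\le B^2\qquad(|t|\le t_*).
$$
We have $(e^{\lambda\rho})''=e^{\lambda\rho}(\lambda^2\rho'^2+\lambda\rho'')$. Fix
$\lambda=\lambda(A,B)$ large. Then $\Phi=\pm e^{\lambda\rho}$, with the sign of
$\rho'(0)$, satisfies
\begin{equation}\label{E:phase}
c_1\le\Phi'\le C_1,\qquad1\le|\Phi''|\le C_1\qquad(|t|\le t_*),
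\end{equation}
where $c_1,C_1>0$ depend only on $A$ and $B$.

Choose $\chi\in C_c^\infty((0,\infty))$ equal to $1$ on $[\rho_*,B^2]$. Choose a nonzero
even function $a\ge0$ in $C_c^\infty((-1,1))$, and put $r_0=|x_0|$. For large $N$, let
$$
a_N(x)=\begin{cases}a(N^2|x-x_0|)&\text{in the non-radial case,}\\
a\big(N^2(|x|-r_0)\big)&\text{in the radial case.}\end{cases}
$$
With $M=2j_1+1$, define
$$
p_N(x,s)=N^{-M}a_N(x)\,\chi(s)\sin(Ne^{\lambda s}).
$$
When $\cG=\cG_\per$, replace $a_N$ in this formula by the sum of its lattice
translates. The seminorms of $p_N$ of order at most $j_1$ tend to zero. So for large
$N$ there are $\eps=\eps_N$ and a nonradiative solution $U=U_N$ for
$f_0+\eps g+\eps p_N$ that satisfy \eqref{E:bad}.

From now on all constants are independent of $N$. Set
\begin{gather*}
f=f_0+\eps g,\qquad F(u)=f(x,|u|^2)u,\qquad S=\eps\,p_N(x,|U|^2)U,\\
k=\sqrt N,\qquad\sigma=N^{-M}\int a_N\,dx\gtrsim N^{-M-6}.
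\end{gather*}
Every seminorm of $f$ is bounded uniformly in $N$. If $\phi$ is a free solution with
Schwartz data, then $\la U(t),\phi(t)\ra\to0$ as $t\to\pm\infty$, and hence
\begin{equation}\label{E:balance}
\iint S\,\bar\phi\,dx\,dt=-\iint F(U)\,\bar\phi\,dx\,dt .
\end{equation}
We will choose $\phi$ so that the left side has modulus at least $c\sigma$, while the
right side is $o(\sigma)$.

\medskip\noindent\emph{Step 2. Size of the high frequencies.}
We claim that
\begin{equation}\label{E:S1}
\|S(t)\|_{L^1}\lesssim\sigma\qquad(t\in\R).
\end{equation}
This needs an argument only in the periodic case. There $|U|\gtrsim1$ wherever
$S\ne0$. Since $U(t)$ is Lipschitz and has bounded mass, only a bounded number of
lattice translates of $a_N$ contribute at each time.

In the non-radial case, the same reasoning gives
$\|S(t)\|_{L^{5/4}}\lesssim\sigma N^{6/5}$. With Bernstein's inequality,
$[P_LS]_{5/4}\lesssim\sigma\min(L,N^2)^{3/5}$. By \eqref{E:linear} with $T=1$,
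$$
\|P_{>K}GS\|_X\lesssim\sigma N^{2(3/5-\nu)}=\sigma k^{3/5}.
$$
In the radial case, the integral of $L^3\la L(x-\cdot)\ra^{-10}$ over any sphere is
$O(L)$. Thus $\|P_LS(t)\|_{L^\infty}\lesssim\sigma L$, and interpolation with
\eqref{E:S1} gives $[P_LS]_{5/4}\lesssim\sigma L^{1/5}$. By \eqref{E:linear} with
$T=K^{1/6}$,
$$
\|P_{>K}GS\|_X\lesssim\sigma K^{-1/12}.
$$
Put $L_*=k^{3/4}$. Proposition \ref{P:high}, with $m$ large in terms of $M$, yields
\begin{equation}\label{E:Uhigh}
\|P_{>L_*}U\|_X\lesssim\begin{cases}\sigma k^{3/5}&\text{in the non-radial case,}\\
\sigma k^{-1/16}&\text{in the radial case.}\end{cases}
\end{equation}

\medskip\noindent\emph{Step 3. The test wave.}
Fix a nonzero real function $\zeta\in C_c^\infty((-t_*,t_*))$. Fix
$b\in C_c^\infty((0,\infty))$ with $b\ge0$ and $b=1$ on $[c_1/2,2C_1]$. Let
$$
q(t)=\chi(\rho(t))\sin(Ne^{\lambda\rho(t)})\,U(t,x_0),\qquad h=\zeta^2q,\qquad
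\hat h(\tau)=\int e^{it\tau}h(t)\,dt .
$$
Define a center $x_*$ and a symbol $\vartheta$ by
$$
\begin{array}{lll}
x_*=x_0,&\vartheta(\tau)=2\pi\,b(\tau/N)\,\tau^{-1/2}&\text{in the non-radial case,}\\[2pt]
x_*=0,&\vartheta(\tau)=2\pi r_0\,b(\tau/N)\sin(r_0\sqrt\tau)&\text{in the radial case.}
\end{array}
$$
Let $\Gamma(t,\cdot)$ be the convolution kernel of $e^{it\Delta}\vartheta(-\Delta)$, and
set
$$
\phi(t,x)=\int\Gamma(t-s,x-x_*)\,h(s)\,ds .
$$
This is a free solution with Schwartz data and frequencies $|\xi|\sim k$. In polar
coordinates,
$$
\phi(t,x_*+x)=\frac1{4\pi^2}\int_0^\infty e^{-it\tau}\,
\frac{\sin(\sqrt\tau|x|)}{|x|}\,\vartheta(\tau)\hat h(\tau)\,d\tau .
$$
Consequently
\begin{equation}\label{E:trace}
\phi(\cdot,x_0)=\beta(i\partial_t)h,\qquad
\beta(\tau)=\begin{cases}b(\tau/N)&\text{in the non-radial case,}\\
b(\tau/N)\sin^2(r_0\sqrt\tau)&\text{in the radial case.}\end{cases}
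\end{equation}

Let $\kappa=k^{-1}$ in the non-radial case and $\kappa=1$ in the radial case, so that
$|\vartheta|\lesssim\kappa$. We have
\begin{equation}\label{E:phi}
\|\phi(0)\|_{L^2}\lesssim\kappa k^{1/2},\qquad
\|\phi(t)\|_{L^\infty}\lesssim\kappa|t|^{-3/2}\quad(|t|\ge2),\qquad
\|\phi\|_{L^1L^\infty}\lesssim k^2 .
\end{equation}
The first bound follows from Plancherel's theorem and $\|h\|_{L^2}\lesssim1$. The second
follows from $|\Gamma(t,x)|\lesssim\kappa|t|^{-3/2}$ for $|t|\ge1$, which is stationary
phase. In the radial case, note that the Hessian of $t|\xi|^2\pm r_0|\xi|$ is
$2t\,\mathrm{Id}+O(1/k)$ on the support of the symbol. The third bound follows from the
first two and Bernstein's inequality.

In the non-radial case we also need
\begin{equation}\label{E:away}
\int\sup_{|x-x_0|\ge1/2}|\phi(t,x)|\,dt\lesssim k^{-1/2}.
\end{equation}
Indeed, here $|\Gamma(t,x)|\lesssim k^{-1}|t|^{-3/2}$ for all $t\ne0$. For $|x|\ge1/2$ and
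$|t|\le c/k$, with $c$ small, integration by parts gives $|\Gamma(t,x)|\lesssim k^{-5}$.
Integrating these two bounds in $t$ proves \eqref{E:away}.

\medskip\noindent\emph{Step 4. The right side of \eqref{E:balance} is $o(\sigma)$.}
Since $\phi$ has frequency $k$, the bounds \eqref{E:low} and \eqref{E:phi} give
$$
\Big|\iint F(P_{\le L_*}U)\bar\phi\,\Big|\lesssim_j(L_*/k)^jk^2=k^{2-j/4},
$$
which is $o(\sigma)$ for large $j$. By \eqref{E:difference} and the Cauchy-Schwarz
inequality,
$$
\Big|\iint\big(F(U)-F(P_{\le L_*}U)\big)\bar\phi\,\Big|
\lesssim\|P_{>L_*}U\|_X\sum_{n\in\Z}\|\phi\|_{X([n,n+1])}.
$$
Use Lemma \ref{L:smoothing} for $|n|\le3$ and the $L^\infty$ bound in \eqref{E:phi} for
the other terms. The sum is $O(\kappa k^{1/2-\nu})=O(\kappa k^{1/20})$. By
\eqref{E:Uhigh}, the product is $O(\sigma k^{-7/20})$ in the non-radial case and
$O(\sigma k^{-1/80})$ in the radial case.

\medskip\noindent\emph{Step 5. The left side of \eqref{E:balance} has size $\sigma$.}
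In the periodic case, the nontrivial lattice translates of $a_N$ contribute
$O(\sigma k^{-1/2})$, by \eqref{E:S1} and \eqref{E:away}. We discard them.

Each point of the support of $a_N$ is within $N^{-2}$ of a point where $U$ and $\phi$
take the same values as at $x_0$. Since $\|\nabla\phi\|_{L^1L^\infty}\lesssim k^3$, replacing
$\phi(t,x)$ by $\phi(t,x_0)$ costs $O(\sigma k^{-1})$. Next, $\beta=O(1)$ and
$\beta',\beta''=O(k^{-1})$, so
$\|\phi(\cdot,x_0)\|_{L^1}\lesssim\|\beta\hat h\|_{H^1}\lesssim1$. Replacing $U(t,x)$ by
$U(t,x_0)$ in $S$ therefore costs $O(\sigma N^{-1})$. By \eqref{E:trace},
\begin{equation}\label{E:signal}
\iint S\bar\phi=\eps\sigma\int q\;\overline{\beta(i\partial_t)(\zeta^2q)}\,dt+o(\sigma).
\end{equation}

Put $z=\zeta q$. The Fourier transform of
$\beta(i\partial_t)(\zeta z)-\zeta\beta(i\partial_t)z$ is
$$
\frac1{2\pi}\int\big(\beta(\tau)-\beta(\tau-\tau')\big)\hat\zeta(\tau')\,
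\hat z(\tau-\tau')\,d\tau' .
$$
Its $H^1$ norm is $O(k^{-1})$, because $\|\hat z\|_{H^1}\lesssim1$. The commutator is thus
$O(k^{-1})$ in $L^1_t$. As $q$ is bounded, the integral on the right of
\eqref{E:signal} equals
\begin{equation}\label{E:square}
\frac1{2\pi}\int\beta(\tau)|\hat z(\tau)|^2\,d\tau+O(k^{-1}).
\end{equation}

It remains to bound this from below. Let $\Omega=[c_1N/2,\,2C_1N]$. We have
$z=\pm\frac1{2i}(z_--z_+)$, where $z_\pm=\zeta\,U(\cdot,x_0)e^{\mp iN\Phi}$ and
$\|z_\pm\|_{L^2}\gtrsim1$. By \eqref{E:phase} and one integration by parts,
$$
|\hat z_\pm(\tau)|\lesssim(N+|\tau|)^{-1}\qquad\text{if }\pm\tau\notin\Omega .
$$
Hence $\int_\Omega|\hat z|^2\ge c_2>0$ for large $N$. In the non-radial case $\beta=1$ on
$\Omega$, so \eqref{E:square} is bounded below.

In the radial case, \eqref{E:phase} and van der Corput's lemma give
$|\hat z|^2\lesssim N^{-1}$. For fixed small $\delta$, the set of $\tau\in\Omega$ with
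$|\sin(r_0\sqrt\tau)|\le\delta$ has measure $O(\delta N)$. It therefore carries at most
$c_2/2$ of the integral of $|\hat z|^2$, and $\int\beta|\hat z|^2\ge\delta^2c_2/2$.

In both cases $|\iint S\bar\phi\,|\gtrsim\sigma$. With Step 4, this contradicts
\eqref{E:balance} for large $N$.
\end{proof}

\section{Convergence of the gradient}\label{S:gradient}

Genericity plays no role in this section.

\begin{proposition}[Localization in $L^4$ implies compactness in $\dot H^1$]
\label{P:gradient}
Let $f$ be admissible, and let $u$ be a bounded solution of \eqref{E:NLS} such that
\begin{equation}\label{E:tight}
\lim_{R\to\infty}\ \sup_{t\ge0}\|u(t)\|_{L^4(|x|>R)}=0 .
\end{equation}
Suppose that $t_n\to+\infty$ and $u(t_n+t)\wto U(t)$ for all $t$. Then
$v(t_n)\to U(0)$ in $\dot H^1$.
\end{proposition}

\begin{proof}
\noindent\emph{Step 1. An exterior estimate.}
Let $\ell$ be large and let $I$ be a time interval of length $\ell$. Put
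$z=(1-\psi(2x/\ell))u$. Then
$$
(i\partial_t+\Delta)z=-f(x,|u|^2)z+e,\qquad\|e(t)\|_{L^2}\lesssim\ell^{-1}.
$$
By \eqref{E:tight}, $f(x,|u|^2)$ is small in $L^\infty_tL^{3/2}(|x|>\ell/2)$. The
endpoint Strichartz estimate lets us absorb the first term, so
$\|z\|_{L^2(I,L^6)}\lesssim1$. By \eqref{E:pointwise} and interpolation,
$$
\|\nabla F(u)\|_{L^1(|x|>\ell)}\lesssim\|z\|_{L^4}^2+\ell^{-1}
\lesssim\|z\|_{L^6}^{3/2}+\ell^{-1}.
$$
H\"older's inequality in time gives
\begin{equation}\label{E:exterior}
\int_I\|\nabla F(u(t))\|_{L^1(|x|>\ell)}\,dt\lesssim\ell^{1/4}.
\end{equation}

\medskip\noindent\emph{Step 2. The far past and the far future are almost orthogonal.}
Fix $\delta\in(0,1)$ and put $\Lambda=P_{>\delta}\nabla$. Constants may now depend on
$\delta$. Let $\Gamma(t,\cdot)$ be the kernel of $e^{it\Delta}P_{>\delta}^2$. For $t\ge1$,
$$
|\Gamma(t,x)|\lesssim t^{-3/2},\qquad\text{and}\qquad
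|\Gamma(t,x)|\lesssim t^{-3}\quad\text{if }|x|\le\delta t,
$$
the second bound by non-stationary phase. For $T$ large and $t_n>T$, set
$$
a_n=-i\int_{t_n+T}^\infty e^{i(t_n-s)\Delta}\Lambda F(u(s))\,ds,\qquad
b_n=i\int_0^{t_n-T}e^{i(t_n-s')\Delta}\Lambda F(u(s'))\,ds' .
$$
Then $|\la a_n,b_n\ra|$ is at most the integral of
$$
|\Gamma(s-s',x-x')|\,|\nabla F(u)(s,x)|\,|\nabla F(u)(s',x')| .
$$
Consider the region $\tau\le s-s'<2\tau$, where $\tau\ge T$ is dyadic. There both $s$ and
$s'$ are within $2\tau$ of $t_n$. The part $|x-x'|\le\delta\tau$ contributes
$O(\tau^{-1})$ by \eqref{E:basic}. In the other part, $|x|$ or $|x'|$ exceeds
$\delta\tau/2$. By \eqref{E:basic} and \eqref{E:exterior}, it contributes
$O(\tau^{-3/2}\cdot\tau\cdot\tau^{1/4})$. Summing over $\tau$,
\begin{equation}\label{E:double}
|\la a_n,b_n\ra|\lesssim T^{-1/4}.
\end{equation}

\medskip\noindent\emph{Step 3. End of the proof.}
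Let $w_n=\Lambda v(t_n)$ and $d_n^\pm=\Lambda D_\pm^Tu(t_n)$. Then
$$
w_n-d_n^+=a_n,\qquad w_n-d_n^-=b_n+e^{it_n\Delta}\Lambda(u_0-u_+).
$$
Moreover $e^{-it_n\Delta}a_n=\Lambda e^{-i(t_n+T)\Delta}v(t_n+T)\wto0$. So
\eqref{E:double} implies
\begin{equation}\label{E:wn}
\limsup_{n\to\infty}|\la w_n-d_n^+,w_n-d_n^-\ra|\lesssim T^{-1/4}.
\end{equation}
The limit $U$ is nonradiative and satisfies \eqref{E:tight} on $\R$. Put
$w=\Lambda U(0)$ and $d^\pm=\Lambda D_\pm^TU(0)$. Steps 1 and 2, applied to $U$ with
\eqref{E:two}, give
\begin{equation}\label{E:w}
|\la w-d^+,w-d^-\ra|\lesssim T^{-1/4}.
\end{equation}

By \eqref{E:tight}, $u(t_n+t)\to U(t)$ in $L^4$ for each $t$. Hence the nonlinear terms
converge in $L^{4/3}$, and $P_{\le K}d_n^\pm\to P_{\le K}d^\pm$ in $L^2$ for each $K$. With
\eqref{E:near}, it follows that $d_n^\pm\to d^\pm$ in $L^2$. Since $w_n\wto w$, the
difference of the inner products in \eqref{E:wn} and \eqref{E:w} is
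$\|w_n\|_{L^2}^2-\|w\|_{L^2}^2+o(1)$. Letting $T\to\infty$, we get
$\|w_n\|_{L^2}\to\|w\|_{L^2}$, and so $w_n\to w$ in $L^2$. Finally,
$\|P_{\le\delta}\nabla(v(t_n)-U(0))\|_{L^2}\le CA\delta$ with $C$ absolute, and $\delta$
is arbitrary.
\end{proof}

Suppose that $g$ is as in Theorem \ref{T:rigidity} and that $u$ satisfies
\eqref{E:tight}. By Lemma \ref{L:limits} and Proposition \ref{P:gradient}, every
sequence $v(t_n)$ with $t_n\to+\infty$ has a subsequence converging in $\dot H^1$ to some
$Q\in\cQ$ with $\|Q\|_{H^1}\le A$. This proves \eqref{E:strong}. Bounded radial solutions
satisfy \eqref{E:tight}, because $|u(t,x)|\lesssim A/|x|$. The radial statement of
Theorem \ref{T:loc} follows.

\section{The defocusing equation}\label{S:defocusing}

\begin{proof}[Proof of Theorem \ref{T:loc}\,\textup{(2)}]
It suffices to check \eqref{E:tight}. If it fails, Lions' lemma provides $t_n$ and $y_n$,
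with $|y_n|\to\infty$, such that $u(t_n,\cdot+y_n)$ has a nonzero weak limit. Since $u$
is continuous in $H^1$, we must have $t_n\to+\infty$. Lemma \ref{L:limits} then gives a
nonzero nonradiative solution of
$$
i\partial_tU+\Delta U+a_\infty|U|^2U=0,\qquad a_\infty\le0 .
$$
Every $H^1$ solution of this equation scatters in $H^1$, by Ginibre-Velo \cite{GV} (see
also \cite[\S7]{DHR}). Thus $e^{-it\Delta}U(t)$ converges strongly to its weak limit $0$.
This contradicts the conservation of mass.
\end{proof}

Equation \eqref{E:NLS} conserves the mass and the energy
$$
\frac12\int|\nabla u|^2\,dx-\frac12\int\!\!\int_0^{|u|^2}f(x,s)\,ds\,dx .
$$
If $f_0$ is bounded above, then so is $f$, and every $H^1$ solution is global and
bounded. For the saturated nonlinearity $f_0=s/(1+s)$, Theorem \ref{T:per} therefore
applies to all data. Taking $f_0=V(x)-s$, we obtain a large data counterpart of the
results of \cite{SW,CM}.

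\begin{corollary}
Let $V$ be a real Schwartz function. For generic $g\in\cG_\loc$ and every $\eps\ne0$,
every $H^1$ solution of
$$
i\partial_tu+\Delta u+V(x)u-|u|^2u+\eps g(x,|u|^2)u=0
$$
is global and satisfies \eqref{E:strong}.
\end{corollary}

The operator $-\Delta-V$ may have any number of eigenvalues, of any multiplicity, as well
as a resonance or an eigenvalue at zero.

\appendix
\section{Solutions with stationary modulus}

\begin{lemma}\label{L:modulus}
Let $U$ be a nonradiative solution of \eqref{E:NLS} such that $|U(t,x)|$ does not depend
on $t$. Then $U=e^{i\omega t}Q$ with $Q\in\cQ$.
\end{lemma}

\begin{proof}
The real potential $V_1=f(x,|U|^2)$ is independent of $t$. It lies in
$L^1\cap L^\infty$, by Corollary \ref{C:smooth}. Thus $U(t)=e^{-itH}U(0)$, where
$H=-\Delta-V_1$.

By the RAGE theorem \cite[Theorem XI.115]{RS}, the component of $U(t)$ in the continuous
subspace of $H$ tends to zero on each ball, in time average. The mass of $U(t)$ in a ball
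is constant, so it is at most the mass of the pure point component. Taking large balls, we
see that the continuous component vanishes.

Since $V_1\in L^{3/2}$, the operator $H$ has finitely many negative eigenvalues
\cite[Theorem XIII.12]{RS}. It has no positive eigenvalues, by Ionescu-Jerison \cite{IJ}
(see also Koch-Tataru \cite{KoT}). Unless $U=0$, we can therefore write
$$
U(t)=\sum_{j=1}^ne^{i\omega_jt}\varphi_j,\qquad0\le\omega_1<\dots<\omega_n,
$$
where the $\varphi_j$ are nonzero continuous eigenfunctions of $H$. If $n\ge2$, the
coefficient of $e^{i(\omega_n-\omega_1)t}$ in $|U|^2$ is $\varphi_n\bar\varphi_1$, so this
product vanishes identically. Then $\varphi_n$ vanishes on a nonempty open set, contrary
to unique continuation \cite[Theorem XIII.57]{RS}. Hence $n=1$.
\end{proof}

\end{document}
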